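# Surfaces of general type with $p_g=0$ and $K^2=5$: a complex surface with $H_1=0$ and simply connected reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a minimal complex surface of general type with $p_g=0$, $K^2=5$ and $H_1(\mathbb Z)=0$. It has no connected covering of degree $2,\dots,60$. It is obtained by lifting an explicit simply connected surface with the same invariants from characteristic $61$.

## 1. Introduction

### Known results

Simply connected minimal complex surfaces of general type with $p_g=0$ were constructed by Barlow [Ba] for $K^2=1$, by Lee and Park [LP] for $K^2=2$, and by Park, Park and Shin [PPS1, PPS2] for $K^2=3,4$. This is still the known range [BSS]. Szabó [Sz] recently found further examples with $K^2=4$. For $K^2\ge5$, to my knowledge, no complex example was known even under the weaker condition $H_1(\mathbb Z)=0$; see the survey [BCP].

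In positive characteristic, Lee and Nakayama [LN] constructed algebraically simply connected examples for $1\le K^2\le4$, except for $K^2=4$ in characteristic $2$. Beyond this range I know only Ekedahl's surfaces with $1\le K^2\le 9$, which are in characteristic $2$ (see [Ek] and the introduction of [LN]).

The Lee–Park method stops at $K^2=4$ because the expected number of moduli is $10-2K^2$. Reyes and Urzúa [RU] constructed singular surfaces with $K^2=5$ whose rational blow-downs are simply connected. They showed that the local-to-global obstruction space is nonzero, and left the existence of a complex smoothing open.

### New results

**Theorem A.** *There is a minimal complex projective surface $S$ of general type with*
$$p_g(S)=q(S)=0,\qquad K_S^2=5,\qquad H_1(S,\mathbb Z)=0,$$
*such that every nontrivial finite quotient of $\pi_1(S)$ has order divisible by $61$. In particular, $S$ has the integral cohomology ring of $\mathbb{CP}^2\#4\overline{\mathbb{CP}}{}^2$ and has no connected covering of degree $2,\dots,60$.*

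**Theorem B.** *Over $k=\overline{\mathbb F}_{61}$ there is a smooth minimal projective surface $S_0$ of general type with*
$$K_{S_0}^2=5,\qquad H^1(\mathcal O_{S_0})=H^2(\mathcal O_{S_0})=0,\qquad \pi_1^{\text{ét}}(S_0)=1,$$
*and with torsion-free Picard group. It has a smooth projective lift to characteristic zero, whose geometric generic fibre is the surface of Theorem A.*

Thus we pass $K^2=4$ in two senses: for simply connected surfaces in a characteristic other than $2$, and for complex surfaces with $H_1=0$.

**What is not proved.** I do not prove that the complex surface $S$ is simply connected. Theorem A does not exclude a perfect fundamental group all of whose nontrivial finite quotients have order divisible by $61$.

### Method

The surface $S_0$ is birationally a cyclic triple cover of a rational surface. One branch curve has a singularity $w^2=u^7$. This produces a simply connected, nef and big curve on $S_0$, which controls the fundamental group. We lift $S_0$ by letting the singularity deform to $w^2=(v-\tau)^6(v+6\tau)$. The deformation ring has dimension at least one and is Artinian modulo $61$, so it has a point in characteristic zero.

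Controlling $\pi_1$ by rational curves is in the spirit of Nori [No]. Lemma 5 adapts an idea of Ramanujam [Ra] on $1$-forms vanishing on a divisor. A special reduction modulo $p$ was used to study a complex surface with $p_g=0$ by Rana, Tevelev and Urzúa [RTU]. We use the standard construction of cyclic covers [Pa].

All the polynomial identities needed are displayed below and can be checked by multiplication modulo $61$.

## 2. A rational curve in characteristic 61

Let $p=61$ and $k=\overline{\mathbb F}_p$. Define polynomials in $k[T]$ by
$$a=T-1,\qquad n=T+27,\qquad b=T^2-7T-7,\qquad m=T^2-7T+32,$$
$$c=T^3-20T^2+2T+33,\qquad h=T^4-5T^3-3T^2+11T+5,\qquad l=28T-9.$$
They satisfy
$$T^4a^3-22b^3=ch,\qquad -9T^2an-24bm=cl,\qquad hm-lb^2=c^2. \tag{1}$$
Indeed, the two sides of these identities expand respectively to
$$\begin{aligned}
&T^7-25T^6+38T^5+33T^4+41T^3+6T^2+7T+43,\\
&28T^4+41T^3+53T^2+52T+8,\\
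&T^6+21T^5-23T^4-14T^3+26T^2+10T-9.
\end{aligned}$$

The discriminant of $c$ is $40\ne0$. The roots of $T,a,n,l$ are $0,1,-27,33$, and $c$ takes the values $33,16,-2,43$ there. So $c$ is prime to $Tanl$, and by (1) it is also prime to $bmh$. Moreover $b(0),m(0)\ne0$, $b(1)=-13$ and $m(-27)=35$. Hence $b$ is prime to $Ta$, and $m$ is prime to $Tn$.

From now on $T=t^3$. Let $X_0=\mathbb P^1\times\mathbb P^1$, with coordinates $(y,u)$. Let $G$ and $F$ be the classes of $\{y=\text{const}\}$ and $\{u=\text{const}\}$. Define $\varphi:\mathbb P^1_t\to X_0$ by
$$y=\frac{t^4a}{b},\qquad u=\frac{-9t^2n}{m}.$$
These functions have the coprime degrees $7$ and $6$. So $\varphi$ is birational onto a curve $B_0$ of class $6G+7F$. Let $\Phi(y,u)=0$ be its equation.

Let $A$ be the smooth rational curve of class $3G+F$ given by
$$\Psi:=uy-y^3-2=(uy-24)-(y^3-22)=0.$$
It contains the three points $p_i=(y_i,24/y_i)$ with $y_i^3=22$. It does not contain $P=(0,0)=\varphi(0)$. By (1),
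$$\varphi^*(y^3-22)=\frac{ch}{b^3},\qquad \varphi^*(uy-24)=\frac{cl}{bm},\qquad \varphi^*\Psi=-\frac{c^3}{mb^3}. \tag{2}$$

Let $X_1\to X_0$ be obtained by blowing up each $p_i$ three times along $A$. Write $e_{i1},e_{i2},e_{i3}$ for the total transforms of the exceptional curves.

**Lemma 1.** *The strict transform $B_1$ of $B_0$ has class $6G+7F-3\sum e_{ij}$. It is smooth except at $P$, where it has equation $w^2=u^7$ in suitable formal coordinates $(u,w)$.*

*Proof.* The polynomial $c(t^3)$ has nine distinct roots. By (2) they map to the points $p_i$. Multiplying $t$ by a cube root of unity multiplies $y$ by the same root, so three of them lie over each $p_i$.

By (2), at each of these roots $y-y_i$ is a local parameter and $\Psi$ vanishes to order $3$. Thus $B_0$ has multiplicity at least $3$ at each of the nine centres. Since $A\cdot B_0=27$, all nine multiplicities equal $3$. Consequently
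$$B_1^2=84-81=3,\qquad K_{X_1}\cdot B_1=-26+27=1,\qquad p_a(B_1)=3.$$

Near $t=0$ choose $\theta\in t\cdot k[[T]]^\times$ with $\theta^2=u$. Then $k[[T]]=k[[\theta^3]]$ and
$$y=\kappa\theta^4+\kappa'\theta^7+O(\theta^{10}).$$
This branch has $\delta$-invariant at least $3$, with equality exactly when $\kappa'\neq0$. Since $p_a(B_1)=3$, equality holds, there is no other branch at $P$, and $B_1$ has no other singularity. Write $y=\beta(\theta^2)+\theta^7\gamma(\theta^2)$ with $\gamma(0)\ne0$, and put $w=(y-\beta(u))/\gamma(u)$. ∎

In particular, $B_0$ is smooth outside $P,p_1,p_2,p_3$. Its three branches at $p_i$ meet $e_{i3}$ in distinct points.

## 3. The surface $S_0$

Blow up $P$ three times along $w=0$. This gives a surface $X_2$ with further classes $e_{41},e_{42},e_{43}$. Let $B$ be the strict transform of $B_1$, and let $\Gamma=e_{43}$. In the chart $w=u^3w_3$ we have
$$B=\{w_3^2=u\},\qquad \Gamma=\{u=0\}. \tag{3}$$

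We keep the same letters for strict transforms. The surface $X_2$ contains the following pairwise disjoint configurations of smooth rational curves:

- $A=3G+F-\sum_{i\le3}\sum_je_{ij}$, with $A^2=-3$;
- $B=6G+7F-3\sum_{i\le3}\sum_je_{ij}-2\sum_je_{4j}$, with $B^2=-9$;
- for $1\le i\le4$, the chain of two $(-2)$-curves $N_i=e_{i1}-e_{i2}$ and $N_i'=e_{i2}-e_{i3}$.

They satisfy
$$B+2A+\sum_{i=1}^4(2N_i+N_i')\sim3\Big(4G+3F-\sum_{i=1}^3(e_{i1}+2e_{i2}+2e_{i3})-e_{42}-e_{43}\Big). \tag{4}$$

Blow up the four points $N_i\cap N_i'$ to obtain $X$, with exceptional curves $M_i$. Then $K_X^2=-8$, $c_2(X)=20$ and $\rho(X)=18$.

Each $M_i$ has multiplicity $3$ in the pullback of the left side of (4). So $B+2A+\sum(2N_i+N_i')$ is still divisible by $3$ on $X$. Its support $\Delta$ is now the disjoint union of $B$ and nine smooth rational $(-3)$-curves.

Let $f:Y\to X$ be the associated normal cyclic triple cover. It is smooth and totally ramified over $\Delta$. Each $(-3)$-curve contributes zero to $\frac43K_X\Delta+\frac49\Delta^2$, and $K_XB=7$. Therefore
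$$K_Y^2=3\big(K_X+\tfrac23\Delta\big)^2=3\big(-8+\tfrac{28}3-4\big)=-8,\qquad c_2(Y)=3\cdot20-2\cdot20=20.$$

The reduced preimages of the nine $(-3)$-curves are disjoint $(-1)$-curves. Contract them. The curve $f^{-1}(M_i)$ is a smooth rational $(-3)$-curve meeting two of them, so it becomes a $(-1)$-curve. Contract these four curves as well, and call the resulting smooth surface $S_0$. After these thirteen contractions,
$$K_{S_0}^2=5,\qquad c_2(S_0)=7,\qquad \chi(\mathcal O_{S_0})=1. \tag{5}$$

Write $K=K_{S_0}$. Let $R,C\subset S_0$ be the images of the reduced preimages of $B$ and $\Gamma$.

**Lemma 2.** *The curve $R$ is smooth and rational. The curve $C$ is rational with one ordinary cusp and no other singularity. The two curves meet only at the cusp, and*
$$R^2=-3,\qquad C^2=-1,\qquad R\cdot C=2,\qquad K\cdot R=K\cdot C=1.$$

*Proof.* We have $R\cong B$ and $R^2=B^2/3=-3$.

The chart (3) contains all of $\Gamma$ except its transverse intersection point with $N_4'$. In this chart the cover is étale-locally $z^3=w_3^2-u$. In the coordinates $(z,w_3)$ we get
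$$R=\{z=0\},\qquad C=\{w_3^2=z^3\}. \tag{6}$$
Thus $f^{-1}(\Gamma)$ is a cuspidal rational curve, smooth over $\Gamma\cap N_4'$, and $R\cdot C=2$.

The self-intersection of $f^{-1}(\Gamma)$ is $-3$. Exactly two contractions affect it, those of the curves over $N_4'$ and $M_4$. Each of these curves meets it transversally in one point at the moment it is contracted. Hence $C^2=-1$. Adjunction gives the canonical degrees. ∎

Put $D=R+2C$. Then
$$D\cdot R=1,\qquad D\cdot C=0,\qquad D^2=1,\qquad K\cdot D=3. \tag{7}$$
In particular, $D$ is nef and big.

## 4. Properties of $S_0$

**Proposition 3.** $\pi_1^{\text{ét}}(S_0)=1$.

*Proof.* The curves $R$ and $C$ are universally homeomorphic to $\mathbb P^1$ and meet in a single point. So every finite étale cover of $R\cup C$ is trivial.

Let $g:S'\to S_0$ be a connected finite étale cover. The effective divisor $g^*D$ is nef with positive square, so its support is connected by the Hodge index theorem. This support is a disjoint union of $\deg g$ copies of $R\cup C$. Hence $\deg g=1$. ∎

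**Proposition 4.** *The surface $S_0$ is minimal and of general type.*

*Proof.* Since $D$ is nef and $K\cdot D>0$, we have $h^0((1-r)K)=0$ for $r\ge2$. Riemann–Roch gives $h^0(rK)\ge1+\frac52r(r-1)$. So $S_0$ is of general type.

A generator $\sigma$ of the covering group of $f$ acts on $S_0$. Its fixed locus consists of $R$ and five isolated points.

- At the point coming from $A$, the differential of $\sigma$ is scalar, because the exceptional curve is pointwise fixed.
- At the other four points the differential is not scalar, because $f^{-1}(M_i)$ is not pointwise fixed.

The $\sigma$-invariant part of $\mathrm{NS}(S_0)_{\mathbb Q}$ has rank at least $18-13=5$. By Proposition 3 and (5), $b_2(S_0)=5$. Hence $\sigma$ acts trivially on $\mathrm{NS}(S_0)_{\mathbb Q}$.

Suppose $E\subset S_0$ is a smooth rational $(-1)$-curve. Then $\sigma(E)\cdot E=-1$, so $\sigma(E)=E$. Put $j=D\cdot E\ge0$. The Hodge index theorem for $K-E$ and $D+jE$ gives
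$$(3-j)^2\ge6(1+j^2).$$
This forces $j=0$, so $E$ is disjoint from $R$.

Contracting $E$ therefore produces an isolated fixed point of $\sigma$. Its two eigenvalues differ from $1$. They also differ from each other, because $E$ is not pointwise fixed. So they are $\zeta,\zeta^2$, where $\zeta$ is a primitive cube root of unity.

The two fixed points on $E$ then have eigenvalues $(\zeta,\zeta)$ and $(\zeta^2,\zeta^2)$. But $S_0$ has only one fixed point with scalar differential. This is a contradiction. ∎

To control $p$-torsion we need the following lemma.

**Lemma 5.** *Every closed regular $1$-form on $S_0$ is zero.*

*Proof.* Let $\pi:S'\to S_0$ be the minimal embedded resolution of the cusp in (6), with successive exceptional curves $E_1,E_2,E_3$. The reduced preimage $\Sigma$ of $R\cup C$ is a normal crossing tree of smooth rational curves. In it, $R$ meets only $E_1$, and $E_3$ meets $E_1$, $E_2$ and $C$. On $S'$,
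$$R^2=-4,\quad E_1^2=-3,\quad E_2^2=-2,\quad E_3^2=-1,\quad C^2=-7.$$

Suppose $\omega\neq0$ is closed and regular. For a component $E$ of $\Sigma$, let $\mu_E$ be the order of vanishing along $E$ of $\pi^*\omega$ as a section of $\Omega^1_{S'}(\log\Sigma)$. The form has no residue along $E$ and pulls back to zero on $E\cong\mathbb P^1$. Hence $\mu_E\ge1$. Put $\Xi=\sum\mu_EE$.

We claim that
$$p\nmid\mu_E\quad\Longrightarrow\quad\Xi\cdot E\le0. \tag{8}$$
Near a general point of $E=\{x=0\}$, take coordinates $(x,s)$ and write
$$\pi^*\omega=x^{\mu_E}\Big(g_1\frac{dx}x+g_2\,ds\Big),$$
where $g_1,g_2$ do not both vanish on $E$. Closedness gives $\mu_Eg_2=\partial g_1/\partial s$ on $E$. If $p\nmid\mu_E$, it follows that $g_1|_E\ne0$. The residue of $\pi^*\omega\in H^0(\Omega^1(\log\Sigma)(-\Xi))$ along $E$ is then a nonzero section of $\mathcal O_E(-\Xi)$. This proves (8).

Next we bound $\mu_R$. A general fibre $\widetilde G$ of $y:Y\to\mathbb P^1$ is a cyclic triple cover of $\mathbb P^1$ branched at eight distinct points, seven on $B$ and one on $A$. So $\deg K_{\widetilde G}=10$ and $R\cdot\widetilde G=7$.

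The bundle $\Omega_Y^1|_{\widetilde G}$ is an extension of line bundles of degrees $0$ and $10$. The form $\omega$ gives a nonzero section of $\Omega^1_Y(-(\mu_R-1)R)|_{\widetilde G}$. Thus $7(\mu_R-1)\le10$, and $\mu_R\le2$.

Applying (8) successively to $R$, $E_1$ and $E_3$ gives
$$\mu_{E_1}\le4\mu_R\le8,\qquad \mu_{E_3}\le3\mu_{E_1}\le24,\qquad \mu_{E_2}+\mu_C\le\mu_{E_3}\le24.$$
So no $\mu_E$ is divisible by $61$, and (8) applies to every component of $\Sigma$. Hence $\Xi\cdot\pi^*D\le0$. But (7) gives $\Xi\cdot\pi^*D=\mu_R>0$, a contradiction. ∎

**Proposition 6.** *We have $H^1(\mathcal O_{S_0})=H^2(\mathcal O_{S_0})=0$, and $\operatorname{Pic}(S_0)$ is torsion-free.*

*Proof.* Use the exact sequences of Zariski sheaves
$$0\to\mathcal O\xrightarrow{g\mapsto g^p}\mathcal O\to d\mathcal O\to0,\qquad 1\to\mathcal O^\times\xrightarrow{g\mapsto g^p}\mathcal O^\times\to d\log\mathcal O^\times\to0.$$
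The sheaves on the right consist of closed regular forms. By Lemma 5 they have no nonzero global sections.

The second sequence shows that $\operatorname{Pic}(S_0)$ has no $p$-torsion. Proposition 3 excludes torsion of order prime to $p$.

The first sequence shows that Frobenius is injective, hence bijective, on $H^1(\mathcal O)$. So $H^1(\mathcal O)$ is spanned by its Frobenius-fixed vectors. These form $H^1_{\text{ét}}(S_0,\mathbb Z/p)$, which is zero by Proposition 3. Thus $H^1(\mathcal O)=0$, and $\chi(\mathcal O)=1$ gives $H^2(\mathcal O)=0$. ∎

This proves Theorem B apart from the existence of the lift.

## 5. Deforming the branch curve

### The deformation ring

Let $\Lambda$ be the ring of Witt vectors of $k$. The points $p_i$ lift to the three $\Lambda$-points defined by $y^3=22$, $uy=24$. They lie on the curve of class $3G+F$ with equation
$$\boldsymbol\Psi=uy-y^3-2-(uy-24)(\lambda_0+\lambda_1y+\lambda_2y^2)-\lambda_3u(y^3-22).$$

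There are $56$ monomials of degree at most $6$ in $y$ and at most $7$ in $u$. Lift $\Phi$ to $\Lambda$ and keep one unit coefficient fixed. Add independent variables $\phi_1,\dots,\phi_{55}$ to the other coefficients, and call the result $\boldsymbol\Phi$.

Over $\Lambda[[\lambda,\phi]]$, the functions $\boldsymbol\Psi$ and $y-y_i$ are formal coordinates along $p_i$. Put $I_i=(\boldsymbol\Psi,(y-y_i)^3)$. The quotient by $I_i^3$ is free of rank $9+6+3=18$. So the conditions $\boldsymbol\Phi\in I_i^3$ for $i=1,2,3$ define a complete local ring
$$\mathcal P=\Lambda[[\lambda_0,\dots,\lambda_3,\phi_1,\dots,\phi_{55}]]/(54\text{ equations}).$$
By Lemma 1 these equations hold at the closed point, which corresponds to $(\Psi,\Phi)$.

We now put $\boldsymbol\Phi\in\mathcal P[[y,u]]$ into normal form. Apply Weierstrass preparation in $y$, complete the square, and apply Weierstrass preparation in $u$. Since $2$ and $7$ are invertible, we obtain
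$$\boldsymbol\Phi=U\cdot\Big(w^2-v^7-\sum_{j=0}^5\alpha_jv^j\Big),\qquad w=\frac{y-\beta(u)}{\gamma(u)},\qquad v=u-u_0. \tag{9}$$
Here $U$ and $\gamma$ are units, $\beta$ and $\gamma$ lift the series of Lemma 1, and $u_0,\alpha_0,\dots,\alpha_5$ lie in the maximal ideal of $\mathcal P$.

### The tangent space

Consider a tangent vector $\mathcal P/p\mathcal P\to k[\varepsilon]/(\varepsilon^2)$. A dot denotes the coefficient of $\varepsilon$.

**Lemma 7.** *If $\dot\alpha_0=\dot\alpha_1=\dot\alpha_2=\dot\alpha_3=0$, then $\dot\alpha_4=0$. If moreover $\dot\alpha_5=0$, the tangent vector is zero.*

*Proof.* On the normalization $\mathbb P^1_t$ of $B_0$, consider the rational function and the rational differential
$$\eta=\frac{\dot\Phi}{\Phi_y},\qquad \nu=\eta\,du=-\frac{\dot\Phi}{\Phi_u}\,dy.$$
Differentiating the parametrization gives
$$dy=\frac{t^3W}{b^2}\,dt,\qquad du=\frac{-9tV}{m^2}\,dt,$$
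where $W=T^3-26T^2+19T+28$ and $V=-T^3+44T+20$.

*Step 1: the point $t=0$.* There $u=\theta^2$ and $w=\theta^7$. By (9) and the hypothesis,
$$\eta=\gamma(\theta^2)\Big(\dot w+\tfrac72\dot u_0\theta^5-\tfrac12\dot\alpha_4\theta-\tfrac12\dot\alpha_5\theta^3\Big),\qquad \dot w\in k[[\theta^2,\theta^7]]. \tag{10}$$
In particular $\eta$ is regular at $t=0$, and $\nu$ vanishes there.

*Step 2: the nine roots of $c(t^3)$.* Put $x=y-y_i$. Since $\boldsymbol\Phi\in I_i^3$, we can write
$$\Phi+\varepsilon\dot\Phi=\sum_{j=0}^3(g_j+\varepsilon\dot g_j)(\Psi+\varepsilon\dot\Psi)^jx^{9-3j}.$$
Let $J=\sum_j jg_j\Psi^{j-1}x^{9-3j}$. On each branch of $B_0$ at $p_i$ we get
$$\dot\Phi\equiv J\dot\Psi,\qquad \Phi_u\equiv J\Psi_u\pmod{x^9}.$$
The cubic $\sum_j g_j(p_i)\xi^j$, with $\xi=\Psi/x^3$, cuts out the three distinct points of $B_1\cap e_{i3}$. Its roots are therefore simple, and $J$ has order exactly $6$ on each branch. Hence
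$$\dot\Phi/\Phi_u\equiv\dot\Psi/\Psi_u\pmod{x^3}.$$
Using $\Psi_u=y$ and (2), we obtain
$$\nu\equiv\frac{cl}{bm}\big(\dot\lambda_0+\dot\lambda_1y+\dot\lambda_2y^2+\dot\lambda_3u\big)\frac{dy}y\pmod{c^3}. \tag{11}$$

*Step 3: the remaining points.* Up to sign, $\nu$ is the Poincaré residue of $(\dot\Phi/\Phi)\,dy\wedge du$, and $B_0$ is smooth at the remaining points. So the poles of $\nu$ are bounded by twice the sum of the polar divisors of $y$ and $u$. That sum consists of the zeros of $bm$ and the point $t=\infty$.

By Steps 1 and 2, $\nu$ vanishes at the zeros of $tc$. Therefore
$$\nu=\frac{t\,c\,Q(t)}{b^2m^2}\,dt$$
for a polynomial $Q$. The pole at infinity has order at most $2$, so $10+\deg Q\le24$. That is, $\deg Q\le14$.

*Step 4: solving the congruence.* Put
$$H=mlW=28T^6-18T^5+50T^4+32T^3+22T^2+30T-12.$$
Then (11) becomes
$$Q\equiv\dot\lambda_0\,t\,\frac H{Ta}+\dot\lambda_1\,t^2\,\frac Hb+\dot\lambda_2\,\frac{T^2aH}{b^2}-9\dot\lambda_3\,\frac{nlW}a\pmod{c^2}.$$
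Modulo $c^2$, the four fractions are respectively
$$\begin{aligned}
Z_0&=-30T^5-3T^4-30T^3+3T^2+26T-2,\\
Z_1&=-30T^5-18T^4-9T^3+14T^2+5T+3,\\
Z_2&=-14T^5-14T^4+33T^3-18T^2-17T-14,\\
Z_3&=21T^5+2T^4+26T^3-3T^2+39.
\end{aligned}$$
This follows from the identities
$$\begin{aligned}
H&=Ta\,Z_0+(30T+42)\,c^2,\\
H&=b\,Z_1+(30T-1)\,c^2,\\
T^2aH&=b^2Z_2+(42T^3-12T^2+22T-22)\,c^2,\\
nlW&=a\,Z_3+40\,c^2.
\end{aligned}$$

Since $c^2$ has degree $18$ in $t$, we have an equality of polynomials
$$Q=\dot\lambda_0tZ_0+\dot\lambda_1t^2Z_1+\dot\lambda_2Z_2-9\dot\lambda_3Z_3.$$
By Step 3 the coefficients of $t^{17},t^{16},t^{15}$ vanish. This gives $\dot\lambda_0=\dot\lambda_1=0$ and $(\dot\lambda_2,-9\dot\lambda_3)=(3s,2s)$ for some $s\in k$. Thus $Q=sZ$, where
$$Z=3Z_2+2Z_3=23T^4+29T^3+T^2+10T+36.$$
It follows that
$$\eta=-\frac s9\cdot\frac{cZ}{b^2V}=-\frac s9\cdot\frac{29+36T+\cdots}{4+29T+\cdots}=-\frac s9\,(53+6T+\cdots). \tag{12}$$

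*Step 5: conclusion.* By (12), $\eta\in k[[T]]=k[[\theta^3]]$. Comparing coefficients of $\theta$ in (10) gives $\dot\alpha_4=0$.

Suppose also $\dot\alpha_5=0$. Then (10) shows that $\eta$ has no $\theta^3$ term, so $s=0$ by (12). Hence all $\dot\lambda_j$ vanish, and $\dot\Phi$ vanishes on $B_0$. So $\dot\Phi$ is a constant multiple of $\Phi$. One nonzero coefficient of $\Phi$ was kept fixed, so $\dot\Phi=0$. ∎

### A point in characteristic zero

Let $\mathcal Q$ be the quotient of $\mathcal P[[\tau]]$ by the six equations expressing
$$v^7+\sum_{j=0}^5\alpha_jv^j=(v-\tau)^6(v+6\tau). \tag{13}$$
Explicitly, these equations are
$$(\alpha_5,\alpha_4,\alpha_3,\alpha_2,\alpha_1,\alpha_0)=(-21\tau^2,\ 70\tau^3,\ -105\tau^4,\ 84\tau^5,\ -35\tau^6,\ 6\tau^7).$$

**Proposition 8.** *There is a local $\Lambda$-homomorphism $\mathcal Q\to\mathfrak o$, where $\mathfrak o$ is the ring of integers of a finite extension of $\Lambda[1/p]$.*

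*Proof.* The ring $\mathcal Q$ is a quotient of a power series ring over $\Lambda$ in $4+55+1=60$ variables by $54+6=60$ equations. By Krull's theorem, $\dim\mathcal Q\ge1$.

Let $\mathfrak m$ be the maximal ideal of $\mathcal P/p\mathcal P$. Lemma 7 and Nakayama's lemma give
$$\mathfrak m=(\alpha_0,\alpha_1,\alpha_2,\alpha_3,\alpha_5),\qquad \alpha_4\in(\alpha_0,\alpha_1,\alpha_2,\alpha_3)+\mathfrak m^2.$$
By the first relation, $\mathfrak m$ maps into $(\tau^2)$ in $\mathcal Q/p\mathcal Q$. So the maximal ideal of $\mathcal Q/p\mathcal Q$ is $(\tau)$. The second relation then gives $70\tau^3\in(\tau^4)$. Since $61\nmid70$, we get $\tau^3=0$ in $\mathcal Q/p\mathcal Q$.

Thus $\mathcal Q/p\mathcal Q$ has finite length, and the complete local ring $\mathcal Q$ is finite over $\Lambda$. Its dimension is at least one, so $\mathcal Q[1/p]\ne0$. Take for $\mathfrak o$ the ring of integers of a residue field of $\mathcal Q[1/p]$. ∎

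## 6. The lift and the complex surface

### End of the proof of Theorem B

Specialize $\boldsymbol\Psi$, $\boldsymbol\Phi$ and $\tau$ to $\mathfrak o$. The divisor $\mathcal A=\{\boldsymbol\Psi=0\}$ in $(\mathbb P^1\times\mathbb P^1)_{\mathfrak o}$ is smooth over $\mathfrak o$, since its special fibre is $A$.

Blow up each section $p_i$ three times along $\mathcal A$. Then blow up the section $\{v=\tau,\ w=0\}$ three times along the formal curve $w=0$. Every centre is a section. So we obtain a smooth projective $\mathfrak o$-scheme $\mathcal X_2$ with special fibre $X_2$.

Put $I_4=(w,(v-\tau)^3)$. For $1\le i\le4$, the ideal $I_i$ pulls back to the ideal of $e_{i1}+e_{i2}+e_{i3}$. We have $\boldsymbol\Phi\in I_i^3$ for $i\le3$. By (9) and (13), we also have $\boldsymbol\Phi\in I_4^2$. Hence
$$\mathcal B=\{\boldsymbol\Phi=0\}-3\sum_{i\le3}\sum_je_{ij}-2\sum_je_{4j}$$
is an effective Cartier divisor on $\mathcal X_2$. Its special fibre is $B$, so it is smooth over $\mathfrak o$.

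The curves $A,B,N_i,N_i'$ have now all been lifted to smooth relative divisors. Those that are disjoint on $X_2$ remain disjoint, by properness. The linear equivalence (4) holds on $\mathcal X_2$ by the same calculation as before.

We can therefore repeat Section 3 over $\mathfrak o$. Blow up the four sections $N_i\cap N_i'$ and take the cyclic triple cover, which is smooth over $\mathfrak o$ because $3$ is invertible. Then contract the thirteen relative $(-1)$-curves by the relative form of Castelnuovo's criterion. The result is a smooth projective morphism
$$\mathcal S\to\operatorname{Spec}\mathfrak o$$
with special fibre $S_0$. ∎

### Proof of Theorem A

Identify an algebraic closure of $\mathfrak o[1/p]$ with $\mathbb C$, and let $S$ be the geometric generic fibre of $\mathcal S$.

*Invariants.* We have $K_S^2=5$ by (5). Proposition 6 and semicontinuity give $p_g(S)=q(S)=0$. Every curve on $S$ specializes to an effective cycle on $S_0$, and $K_{S_0}$ is nef by Proposition 4. So $K_S$ is nef, and $S$ is minimal of general type.

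*First homology.* Let $L$ be a torsion line bundle on $S$. After a finite extension of $\mathfrak o$, it extends to a line bundle $\mathcal L$ on the regular scheme $\mathcal S$. The special fibre is an irreducible principal divisor, so $\mathcal L$ is torsion as well. By Proposition 6, $\mathcal L|_{S_0}$ is trivial.

Since $H^1(\mathcal O_{S_0})=0$, a trivializing section of $\mathcal L|_{S_0}$ lifts to $\mathcal S$. By properness the lift vanishes nowhere. Hence $L$ is trivial.

The group $H_1(S,\mathbb Z)$ is finite because $q(S)=0$, and it is dual to the torsion subgroup of $\operatorname{Pic}(S)$. Therefore $H_1(S,\mathbb Z)=0$.

It follows that $H^2(S,\mathbb Z)$ is a unimodular lattice of signature $(1,4)$. It is odd because $8\nmid3$, so it is $\langle1\rangle\oplus\langle-1\rangle^4$. This gives the stated cohomology ring.

*Finite quotients.* Grothendieck's specialization theorem [SGA1, Exp. X, Cor. 3.9] states that, for a smooth proper family with geometrically connected fibres, specialization induces an isomorphism between the maximal prime-to-$p$ quotients of the étale fundamental groups of the geometric generic and special fibres.

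By Proposition 3 and the Riemann existence theorem, $\pi_1(S)$ therefore has no nontrivial finite quotient of order prime to $61$. A connected covering of degree $r$ with $2\le r\le60$ would give such a quotient inside the symmetric group $\mathfrak S_r$. So no such covering exists. ∎

**Remark.** When $\tau\ne0$, the cuspidal curve $C$ lifts to the smooth elliptic curve $z^3=w_3^2-7\tau$, which meets the lift of $R$ in two points. This is why the proof of Proposition 3 does not apply directly to $S$, and why I leave open whether $\pi_1(S)=1$.
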